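# An exponentially small bound on the critical temperature of the attractive Fermi gas in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin 1/2 fermions in three dimensions with a short-range attraction of strength $g$, with no restriction to quasi-free states. We prove that the gas is normal at all temperatures $e^{-c/g}\le T\le1$. Uniformly in the volume, there is no off-diagonal long-range order in any pairing channel, the pair susceptibility is at most logarithmic in $1/T$, and the Fermi surface is sharp on the scale $T$. Up to the value of $c$, this lower end of the temperature range is the one predicted by BCS theory. At lower temperatures, including $T=0$, the pair amplitude is exponentially small. The proof uses concentration of measure and an inequality for mixed discriminants instead of a renormalization group expansion.

## 1 Introduction and Main Results

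BCS theory [1] predicts that a weak attraction of strength $g$ makes a Fermi gas superfluid below a temperature of the form $e^{-\mathrm{const}/g}$. Three approximations separate this theory from the many-body Hamiltonian: only quasi-free states are admitted, they are taken to be invariant under translations and spin rotations, and the direct and exchange energies are dropped. Within the resulting theory the exponential law is a theorem [2, 3]. Bräunlich, Hainzl and Seiringer [4] showed that for suitable short-range interactions the third approximation only shifts the chemical potential. Translation invariance has been justified in certain cases in [5].

This leaves the first approximation. It is harmless for the reduced BCS Hamiltonian (see [6] for a recent proof). For a local interaction, however, its errors are powers of $g$, while the effect in question is exponentially small. One may therefore ask whether the true gas stays normal down to the BCS scale.

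In two dimensions this was proved by constructive renormalization [7, 8], in the stronger sense of Salmhofer's Fermi liquid criterion [9]. The three-dimensional problem has been open since the 1990s, because the decomposition of the Fermi surface into sectors used in those works loses powers of $T$. Magnen and Rivasseau treated a single scale [10], and Disertori, Magnen and Rivasseau the contributions that need no renormalization [11]. To our knowledge, the complete non-perturbative results in three dimensions, such as those based on [12], require $T$ to exceed a power of $g$.

In this paper we prove that the three-dimensional attractive gas is normal down to $T=e^{-c/g}$. The result concerns the Gibbs state of a Hamiltonian, with no frequency cutoff and no counterterms.

### 1.1 The Model

We consider spin 1/2 fermions on a cubic torus $\Lambda$ at chemical potential $\mu>0$. Let $f(x)=(2\pi)^{-3/2}e^{-x^2/2}$, let $f_x$ be its periodized translate, and put $P_x=a_\downarrow(f_x)a_\uparrow(f_x)$. The Hamiltonian on Fock space is

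$$H_h=\sum_\sigma\int_\Lambda a^*_\sigma(x)(-\Delta-\mu)a_\sigma(x)\,dx-g\int_\Lambda P_x^*P_x\,dx-h\int_\Lambda(P_x+P_x^*)\,dx .$$

The interaction is a contact attraction smeared over a finite length, which we have scaled to one. The field $h\ge0$ serves to detect symmetry breaking. For this model the BCS gap equation gives

$$T_c^{\rm BCS}=\exp\Big(-\frac{4\pi^2e^{2\mu}+o(1)}{g\sqrt\mu}\Big)\qquad\text{as } g\to0. \tag{1.1}$$

Let $\langle\cdot\rangle_h$ be the Gibbs state at temperature $T=1/\beta$, or any ground state if $T=0$. The *pair amplitude* and the *pair susceptibility* are

$$M(h)=\frac1{|\Lambda|}\,\mathrm{Re}\int_\Lambda\langle P_x\rangle_h\,dx,\qquad \chi_T=\int_0^\beta dt\int_\Lambda dx\,\big\langle e^{tH_0}P_xe^{-tH_0}P_0^*\big\rangle_0 .$$

We write $\hat\gamma(p)$ for the momentum distribution of one spin component at $h=0$. We write $\gamma^{(2)}(x,x';y,y')$ for any spin component of the two-particle density matrix at $h=0$.

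### 1.2 Main Results

**Theorem 1 (Normal phase down to the BCS scale).** *For every $\mu>0$ there are $c,C>0$ such that the following holds for $0<g\le c$, $e^{-c/g}\le T\le1$, and all sufficiently large $\Lambda$.*

*(i) With $E(x)=\exp(-|x|/(C\beta^5))$,*
$$|\gamma^{(2)}(x,x';y,y')|\le C\beta^2\big(E(x-y)E(x'-y')+E(x-y')E(x'-y)\big).$$
*In particular, the operator $\gamma^{(2)}$ is bounded uniformly in $\Lambda$.*

*(ii) $\chi_T\le C\ln(2+\beta)$, and $0\le M(h)\le2\chi_Th$ for all $h\ge0$.*

*(iii) If $T\le c$, there is a $p_F>0$ such that $\hat\gamma(p)-\hat\gamma(p')\ge\frac12$ whenever $p_F-|p|$ and $|p'|-p_F$ lie in $[CT,2CT]$.*

Part (i) excludes off-diagonal long-range order for every pairing symmetry, and part (ii) excludes a spontaneous pair amplitude. Thus superfluidity at weak coupling can set in only below $e^{-c/g}$. (The range $T>1$ is covered by ordinary perturbation theory and is not discussed here.) Part (iii) says that the normal state has a Fermi surface.

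**Theorem 2 (Size of the pair amplitude).** *For every $\mu>0$ there is a $c>0$ such that, for $0<g\le c$, $0\le T\le e^{-c/g}$ and $0\le h\le e^{-c/(2g)}$,*
$$\limsup_{|\Lambda|\to\infty}M(h)\le e^{-c/(3g)}.$$

*Remark.* Our $c$ is not the constant in (1.1), and we prove no lower bound on the critical temperature. The attractive sign is essential for the method. We control one derivative of the self-energy, while the criterion of [9] asks for two.

Let us outline the proof. The attraction is equivalent to a Gaussian field weighted by the square of a determinant [13]. In a region whose size is a large power of $\beta$, we show that this measure agrees with a log-concave one up to an event of probability $e^{-\mathrm{const}/g}$. The Poincaré inequality then makes the self-energy Lipschitz, so the Fermi sphere persists. Its curvature gives a Sobolev inequality for the random propagator, which supplies the concentration needed to close the argument. Finally, a correlation inequality carries the result to arbitrary volumes.

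Some of these ideas have precedents. Concentration combined with dispersive bounds was used for the Anderson model in [14]. The Sobolev inequality is of the type in [15]. The last step is a finite-size criterion in the spirit of [16]. Inequality (2.3) is an instance of the triangle inequalities known for Lorentzian polynomials [17].

## 2 Proofs

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $\mu$. The letter $\kappa$ denotes absolute constants that may change from line to line. Five parameters are chosen in the following order, each depending on $\mu$ and its predecessors: a small $\varepsilon$, a large $K$, a large integer $m$, a large $\lambda_0$, and a small $c_0$. We put

$$\lambda=\beta+\lambda_0,\quad L=\ln\lambda,\quad\theta=\lambda^{-5},\quad\ell=\lambda^m,\quad N=\lceil\beta\rceil,\quad s=\beta/N\in[\tfrac12,1],$$

and assume $gL\le c_0$. This holds under the hypotheses of Theorem 1 if $c$ is small.

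A quantity is *negligible* if it is $O(\lambda^\kappa\ell^{-1/\kappa})$, and *tiny* if it is $O(\ell^\kappa e^{-c(K)/g})$. By the choice of $m$, negligible quantities are smaller than any fixed power of $1/\lambda$. By the choice of $c_0$, tiny ones are smaller than any fixed power of $1/\ell$.

### 2.1 A Correlation Inequality

We work on $\Lambda$ or on $\mathbb R^3$. An *ordinary point* $u=(t_u,x_u)$, with $0\le t_u<\beta$, carries the function $f_u=f_{x_u}$. A *sharp point* has $t_u\in s\mathbb Z$ and carries $f_u=\delta_{x_u}$. With $\xi=-\Delta-\mu$, let

$$G_0(u,v)=\big\langle f_u,\;e^{-t\xi}\big(1_{t>0}-(1+e^{\beta\xi})^{-1}\big)f_v\big\rangle,\qquad t=t_u-t_v .$$

This kernel is real and bounded. By a contour shift, $|G_0(u,v)|\lesssim\lambda^\kappa e^{-|x_u-x_v|/(C\beta)}$.

Let $\mathsf m$ be a finite measure on the ordinary points, and let $A,B$ be tuples of points of equal length. Put

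$$Z(A;B)=\sum_{k\ge0}\frac1{k!}\int\big(\det G_0(AS;BS)\big)^2\,\mathsf m^{\otimes k}(dS),\qquad Z=Z(\emptyset;\emptyset)\ge1 . \tag{2.1}$$

Here $G_0(AS;BS)$ is the matrix with rows labelled by $A,S$ and columns by $B,S$. Let $\mathcal C(u,v)=Z(u;v)/Z$ and $\rho=\mathcal C^{1/2}$. Let $\bar G(u,v)$ be defined like $\mathcal C(u,v)$, but with the integrand $\det G_0(uS;vS)\det G_0(S;S)$.

For $\mathsf m=g\,dt\,dx$ on $\Lambda$, these are the Dyson series of the Gibbs state, with one determinant for each spin. Thus $\bar G$ is the one-particle Green function and $\mathcal C$ is the time-ordered pair correlation.

Minors of $G_0$ on ordinary points are bounded by one, by Hölder's inequality for traces. Hence the series converge. For $\mathsf m$ of bounded support and bounded density, they are continuous under Riemann approximation of $\mathsf m$ and under $\Lambda\to\mathbb R^3$, uniformly for points in compact sets.

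**Lemma 1.** *(a) If $\mathsf m$ depends on a parameter, with derivative $\dot{\mathsf m}$, then*

$$\begin{aligned}|\dot{\mathcal C}(u,v)|&\le\int\big(2\rho(z,z)\rho(u,v)\rho(u,z)\rho(z,v)+\rho(u,z)^2\rho(z,v)^2\big)\,|\dot{\mathsf m}|(dz),\\ |\dot{\bar G}(u,v)|&\le\int\rho(z,z)\rho(u,z)\rho(z,v)\,|\dot{\mathsf m}|(dz).\end{aligned}\tag{2.2}$$

*Here $u$ and $v$ may also be real linear combinations of points. Moreover,*

$$\Big|\big(Z(uu';vv')/Z\big)^{1/2}-\rho(u,v)\rho(u',v')\Big|\le\rho(u,v')\rho(u',v). \tag{2.3}$$

*(b) $\operatorname{Tr}e^{-\beta H_h}\le e^{h^2\beta|\Lambda|\chi_T}\operatorname{Tr}e^{-\beta H_0}$.*

*Proof.* By approximation we may assume that $\mathsf m$ has finitely many atoms $z$, with masses $\mathsf m_z$. The mixed discriminant $\mathsf D(A_1,\dots,A_d)$ of $d\times d$ matrices is the coefficient of $t_1\cdots t_d$ in $\det\sum t_iA_i$. Alexandrov's theorem [18] says that for $A_3,\dots,A_d\ge0$ the form $\mathsf D(\cdot,\cdot,A_3,\dots,A_d)$ on Hermitian matrices has at most one positive eigenvalue.

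Index the coordinates by the atoms and by $v,v'$. Let $e_w$ be the unit vectors, $b_w=G_0(w,\cdot)$, and $A_z=e_ze_z^*+\mathsf m_zb_zb_z^*$. Evaluate the form $\mathsf D(\cdot,\cdot,(A_z)_z)$ on the four matrices $b_ub_u^*$, $b_{u'}b_{u'}^*$, $e_ve_v^*$, $e_{v'}e_{v'}^*$. The resulting $4\times4$ matrix has zero diagonal, and its products of opposite entries are

$$X_1^2=Z\,Z(uu';vv'),\qquad X_2^2=Z(u;v)Z(u';v'),\qquad X_3^2=Z(u;v')Z(u';v).$$

Its determinant is nonpositive by Alexandrov's theorem, and equals

$$-(X_1+X_2+X_3)(X_2+X_3-X_1)(X_1+X_3-X_2)(X_1+X_2-X_3).$$

So the $X_i$ satisfy the triangle inequalities, which is (2.3).

Since $\dot Z(A;B)=\int Z(Az;Bz)\,\dot{\mathsf m}(dz)$, the first bound in (2.2) follows. The argument holds for arbitrary matrix entries. Adding $y$ to the single entry $G_0(u,v)$ replaces $\mathcal C(u,v)$ by $\mathcal C+2y\bar G+y^2$, and letting $y\to\infty$ gives the second bound.

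(b) The ratio of the traces is $\sum_kh^{2k}Z_k/Z$, where $Z_k=(k!)^{-2}\iint Z(A;B)\,dA\,dB$ with $|A|=|B|=k$. Discretize these integrals with $J$ points, and absorb the weights into additional rows $b_y$ and columns. Then $k!\,(J-k)!\,Z_k$ is the mixed discriminant of $k$ copies of $\sum b_yb_y^*$, $J-k$ copies of $\sum e_ye_y^*$, and the $A_z$. By Alexandrov's theorem it is log-concave in $k$. Hence $Z_k/Z\le(Z_1/Z)^k/k!$, and $Z_1/Z=\beta|\Lambda|\chi_T$. ∎

### 2.2 Reduction to a Bounded Region

A *profile* is a function $\mathsf g(x)$ with values in $[0,g]$ and Lipschitz constant at most $g/\ell$. It defines the measure $\mathsf m=\mathsf g(x)\,dt\,dx$. Let $\mathcal P_\Lambda$ be the set of profiles on $\Lambda$, and let $\mathcal P$ be the set of profiles on $\mathbb R^3$ supported in $\mathcal B=\{|x|\le10\ell\}$.

**Proposition 1.** *For every profile in $\mathcal P$ and all points $u,v$:*

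*(a) $\rho(u,v)\le\lambda e^{-\theta|x_u-x_v|}$.*

*(b) The integral of $\mathcal C(u,v)$ over all ordinary points $u$ is $\lesssim K\ln(2+\beta)$.*

*(c) The Fourier transform of $x\mapsto-\bar G((0,x),(0,0))$, taken at sharp points, satisfies Theorem 1(iii) with $\frac23$ in place of $\frac12$.*

We prove this in Sections 2.3–2.7.

*Proof of Theorem 1.* Write $r=|x_u-x_v|$ and $W(r)=e^{-\theta r/2}(1+\theta r)^{-4}$. Then $W*W\lesssim\lambda^\kappa W$, and similarly for $W^2$. We claim that for large $\Lambda$ and all profiles in $\mathcal P_\Lambda$,

$$\rho(u,v)\le3\lambda e^{-\theta r}\quad(r\le\ell),\qquad\rho(u,v)\le W(r)\quad(r>\ell). \tag{2.4}$$

Suppose (2.4) holds on $\tau\mathcal P_\Lambda$ for some $\tau\in[0,1]$, so that $\rho\lesssim\lambda W$ there. We show that it then holds with $2\lambda$ in place of $3\lambda$ and $W/2$ in place of $W$. These stronger bounds are true for $\tau=0$, so the claim follows by continuity in $\tau$.

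Let $r\le\ell$, and place $x_v$ at the origin. Interpolate linearly between $\mathsf g$ and $\min\{\mathsf g,\tau g(10-|x|/\ell)_+\}$. These two profiles agree for $|x|\le9\ell$. By (2.2), $\mathcal C(u,v)$ and $\bar G(u,v)$ change by at most $\lambda^\kappa e^{-8\theta\ell}$. For the truncated profile we let $\Lambda\to\mathbb R^3$ and apply Proposition 1(a). This gives $\rho\le2\lambda e^{-\theta r}$.

Next, let $b(\sigma)\le1$ be the supremum of $\rho/W$ over $r>\ell$ for the profile $\sigma\mathsf g$, where $0\le\sigma\le1$. Then $\rho\le3\lambda e^{-\theta r}+bW$ everywhere. Inserting this in (2.2) gives, for $r>\ell$,

$$|\partial_\sigma\mathcal C(u,v)|\le\lambda^\kappa\big(b(\sigma)^2+e^{-\theta\ell/2}\big)W(r)^2 .$$

Also $b(0)\le\lambda^\kappa e^{-\theta\ell/4}$. Grönwall's inequality yields $b(1)^2\le\exp(\lambda^\kappa-\theta\ell/2)\le\frac14$, because $m$ is large. This proves (2.4).

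Now take $\mathsf g\equiv g$. By the Cauchy–Schwarz inequality in the series, and (2.3) for equal spins, each component of $\gamma^{(2)}$ is at most $\rho(u,v)\rho(u',v')+\rho(u,v')\rho(u',v)$ at the corresponding sharp points. So (2.4) gives (i).

By the truncation above and (2.4), parts (b) and (c) of Proposition 1 transfer to $\Lambda$ with negligible errors. This gives the bound on $\chi_T$, and (iii). The pressure $\mathsf p(T,h)=T|\Lambda|^{-1}\ln\operatorname{Tr}e^{-\beta H_h}$ is even and convex in $h$, with derivative $2M(h)$. By Lemma 1(b),

$$0\le2hM(h)\le\mathsf p(T,2h)-\mathsf p(T,0)\le4\chi_Th^2 .\qquad∎$$

*Proof of Theorem 2.* Let $T_*=e^{-c/g}$. The pressure is increasing and convex in $T$, and $0\le\mathsf p(T,0)\lesssim1$ for $T\le1$. Hence, for $T\le T_*$ and $h_1=2\sqrt{T_*}$,

$$\mathsf p(T,h_1)-\mathsf p(T,0)\le\mathsf p(T_*,h_1)-\mathsf p(T_*,0)+CT_*\le CT_*\ln(1/T_*).$$

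Convexity in $h$ gives $M(h)\le C\sqrt{T_*}\ln(1/T_*)$ for $h\le\sqrt{T_*}$. For small $g$ this is at most $e^{-c/(3g)}$. ∎

### 2.3 The Random Operator

Fix a small mesh $\delta$ with $s/\delta\in\mathbb N$. The *atoms* are the ordinary points $z$ with $t_z\in\delta(\mathbb Z+\frac12)$ and $x_z\in\delta\mathbb Z^3\cap\mathcal B$. From now on $\int dz$ means $\delta^4$ times the sum over atoms, and $\|\psi\|$ is the corresponding $L^2$ norm. We take $\mathsf m=\mathsf g(x_z)\,dz$. All bounds will be uniform in small $\delta$, so it suffices to prove Proposition 1 in this setting, with $\frac34$ in part (c).

Under $\mathbb P_0$, let the $\varphi(z)$ be independent centered Gaussians of variance $\mathsf g(x_z)\delta^{-4}$. Put $F=\det(1+G_0\varphi)$, and let $G$ solve $G=G_0-G_0\varphi G$. Expanding the determinants in principal minors gives $Z=\mathbb E_0F^2$. With $d\mathbb P=F^2\,d\mathbb P_0/Z$, it also gives

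$$\bar G(u,v)=\mathbb E\,G(u,v),\qquad\mathcal C(u,v)=\mathbb E\,G(u,v)^2 .$$

We divide time into $N$ slabs of length $s$. For $t'\le t$ in one slab, let $U(t,t')$ be the following propagator on $L^2(\mathbb R^3)$. It follows $e^{-t\xi}$ between atom times. At each atom time strictly between $t'$ and $t$, it multiplies by $1-\delta^4\sum\varphi(z)|f_z\rangle\langle f_z|$, summed over the atoms at that time. Put $V(t,t')=U(t,t')-e^{-(t-t')\xi}$.

Let $\mathfrak h$ be the space of sequences $(u_j)$ in $L^2(\mathbb R^3)$ with $u_{j+N}=-u_j$. Let $(\mathsf Su)_j=u_{j-1}$, and let $U$ and $V$ act on $u_j$ as $U(js,js-s)$ and $V(js,js-s)$. Define

$$D=1-U\mathsf S,\qquad\mathbf G=D^{-1}.$$

For $\varphi=0$, $D$ is the Fourier multiplier $d(\omega,p)=1-e^{-i\omega-s(p^2-\mu)}$, with $\omega\in\frac{2\pi}N(\mathbb Z+\frac12)$ modulo $2\pi$.

The equation for $G(\cdot,v)$ is this evolution with an additional jump $f_v$ at time $t_v$. Solving it slab by slab gives

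$$G(u,v)=G^{\rm loc}(u,v)+\langle r_u,\mathbf G\,l_v\rangle,\qquad\partial_z\mathbf G=-\mathbf G\,|l_z\rangle\langle r_z|\,\mathbf G. \tag{2.5}$$

The notation is as follows.

- $\partial_z$ is the gradient in $L^2(dz)$.
- For an ordinary point $z$ in the $j$th slab, $l_z$ is $U(js,t_z)f_z$ placed at index $j$, and $r_z$ is $U(t_z,js-s)^*f_z$ placed at index $j-1$.
- For a sharp point $v$, $l_v=U\mathsf S\delta_v$ and $r_v=(U\mathsf S)^*\delta_v$.
- $G^{\rm loc}(u,v)$ is zero or a matrix element of a single $U(t,t')$.

Between sharp points, $G$ is the integral kernel of $\mathbf G-1$.

### 2.4 Regular Fields

Divide space into unit cubes. A *site* $a=(j,x)\in\mathbb Z_N\times\mathbb Z^3$ is a time index together with such a cube. An operator $X$ on $\mathfrak h$ has blocks $X(a,b)$. We write $\|u\|_p$ for the $\ell^p$ norm over sites of the local $L^2$ norms, and $\|X\|_{p\to p'}$ for the associated operator norms. Fix

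$$n=20,\qquad\frac1q=\frac12-\frac1n,\qquad\frac1{q'}=\frac12+\frac1n .$$

For two sites, let $r$ be one plus their spatial distance and let $t$ be their distance in $\mathbb Z_N$. We use the weights

$$w_1=r^{-1-2/n}(r+t)^{-1+2/n},\qquad w_2=r^{-1}.$$

Consider cubes $a+\{0,\dots,R-1\}^4$ of sites, with time taken modulo $N$ and $R$ a power of two. Two cubes $B,B'$ of side $R$ form a *Whitney pair* if the spatial sup-distance of their base points lies in $[10R,40R]$, or if $R=1$ and this distance is at most $40$. For a kernel $k(a,b)$, let

$$[k]_{w,B,B'}=R^{-8/n}\|k/w\|_{\ell^n(B\times B')},$$

and let $[k]_w$ be the supremum over Whitney pairs. For an operator $X$ we take $k(a,b)=\|X(a,b)\|_{\rm HS}$.

Put $\varpi(x)=e^{-|x|}(1+|x|)^{-4}$ and $\varpi_2(x,y)=\int_{\mathcal B}\varpi(x-y')\varpi(y'-y)\,dy'$, so that $\varpi_2\lesssim\varpi(x-y)$. For $i=1,2$, let $\mathcal G_i$ be the set of fields $\varphi$ with the following four properties.

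- **(R1)** The kernels of all $V(t,t')$, and their derivatives up to order six, are bounded by $i\varepsilon\varpi_2$.
- **(R2)** $D$ is invertible and $\|\mathbf G\|\le\lambda^{2+i}$.
- **(R3)** $[\mathbf G-1]_{w_1}\le iK$.
- **(R4)** $[Q_I-1_I]_{w_2}\le iK\ln(2+|I|)$ for every interval $I\subset\mathbb Z_N$, where $Q_I$ is either $\mathbf G1_I\mathbf G^*$ or $\mathbf G^*1_I\mathbf G$.

Under (R1), $l_u$, $r_u$ and their derivatives up to order six are $\lesssim\varpi(\cdot-x_u)$, and $|G^{\rm loc}(u,v)|\lesssim\varpi(x_u-x_v)$. The *test operators* are $\mathbf G-1$, with weight $w=w_1$, and $(Q_I-1_I)/\ln(2+|I|)$, with weight $w=w_2$.

**Lemma 2.** *For $\varphi\in\mathcal G_2$ the following hold, also with $\mathbf G^*$ in place of $\mathbf G$.*

*(a) If $l$ lives at one time index and $|l|\lesssim e^{-|x-x_0|/2}$, then $\|1_I\mathbf Gl\|^2\lesssim K\ln(2+|I|)$. For $|\vartheta|\le\theta$ and all $u\in\mathfrak h$, $\|e^{\vartheta\cdot x}\mathbf Ge^{-\vartheta\cdot x}u\|\le2\|\mathbf Gu\|$.*

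*(b) $\|\mathbf G\|_{q'\to n}\lesssim K$.*

*(c) For every test operator $X$ and every Whitney pair of side $R$,*
$$\Big[\int\psi(z)\,\partial_zX\,dz\Big]_w\lesssim K^2\|\psi\|,\qquad\Big[\Big(\int\|\partial_zX(\cdot,\cdot)\|^2_{\rm HS}\,dz\Big)^{1/2}\Big]_{w,B,B'}\lesssim K^2\sqrt{\ln2R}.$$

*Moreover, $\mathcal G_2$ contains the closed $\eta$-neighborhood of $\mathcal G_1$, where $\eta$ is a small multiple of $\varepsilon K^{-2}$.*

*Proof.* (a) The first claim follows from the diagonal blocks in (R4). For the second, $\|e^{\vartheta\cdot x}De^{-\vartheta\cdot x}-D\|\lesssim\theta$ by (R1), while $\theta\|\mathbf G\|\le1/\lambda$. In particular, the kernels of the test operators are bounded by $\lambda^\kappa e^{-\theta|x-y|/2}$.

(b) Consider the part of $1_I(Q_I-1_I)1_I$ at spatial distance of order $R$. It is banded with respect to spatial cubes of side $R$. Its norm from $\ell^{n'}$ to $\ell^n$, where $n'$ is dual to $n$, is therefore controlled by the $\ell^n$ norm of its kernel on one pair of such cubes. By (R4) this is

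$$\lesssim K\ln(2+|I|)\,(1+|I|/R)^{2/n}R^{8/n-1}.$$

Summing over dyadic $R$ gives $\|1_I\mathbf G1_I\|_{2\to n}^2\lesssim K|I|^{2/n}\ln(2+|I|)$.

Let $0<h\le1$, and choose a partition $\sum\phi_k(j)^2=1$ of time on the scale $\min\{1/h,N\}$. We have $\phi_ku=\mathbf GD\phi_ku$, $\|u\|_n^2\le\sum\|\phi_ku\|_n^2$, and $\sum\|D\phi_ku\|^2\lesssim\|Du\|^2+h^2\|u\|^2$. Hence

$$\|u\|_n^2\lesssim Kh^{-2/n}\ln(2+1/h)\,\big(\|Du\|^2+h^2\|u\|^2\big),$$

and the same holds with $D^*$.

Let $\mathcal H=\begin{pmatrix}0&D\\D^*&0\end{pmatrix}$. The last inequality bounds $\|(\mathcal H\pm ih)^{-1}\|_{2\to n}$. We interpolate with $\|(\mathcal H\pm ih)^{-1}\|\le1/h$ to bound the $2\to q$ norm, giving weight $\frac19$ to the former bound. By duality,

$$h\,\big\|(\mathcal H-ih)^{-1}(\mathcal H-2ih)^{-1}\big\|_{q'\to n}\lesssim Kh^{1/18}\ln(2+1/h).$$

Up to a factor $-i$, the operators $h(\mathcal H-ih)^{-1}(\mathcal H-2ih)^{-1}$ with $h=\frac12,\frac14,\dots$ sum to $\mathcal H^{-1}-(\mathcal H-i)^{-1}$. This proves (b).

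(c) Let $\Psi=\int\psi(z)|l_z\rangle\langle r_z|\,dz$. In the direction $\psi$, the derivative of $\mathbf G$ is $-\mathbf G\Psi\mathbf G$. The derivative of $Q_I=\mathbf G1_I\mathbf G^*$ is $-\mathbf G\Psi Q_I$ plus its adjoint, and the other $Q_I$ is analogous.

By (R1), $\Psi$ is a sum over $k\in\mathbb Z^3$ of a block diagonal operator times a shift by $k$ in space and one step in time. The $k$th block diagonal operator has Hilbert–Schmidt norm $\lesssim e^{-|k|/2}\|\psi\|$. Similarly,

$$\int\|1_aAl_z\|^2\,\|1_bA'^*r_z\|^2\,dz\lesssim\sum_ke^{-|k|/2}\sum_c\|A(a,c)\|^2\,\|A'(c_k,b)\|^2 ,$$

where $c_k$ is the shifted site. A shift changes $[\cdot]_w$ by at most a polynomial in $k$, by (A.1). Both bounds thus follow from (b) and Lemma 6 in Appendix A.

For the last statement, move along a segment of length at most $\eta$ starting in $\mathcal G_1$. While the segment stays in $\mathcal G_2$, the norms in (R3) and (R4) change at a rate $\lesssim K^2$. Since $\|\mathbf G\Psi\|\lesssim\sqrt{KL}\,\|\psi\|$ by (a), $\ln\|\mathbf G\|$ changes at a rate $\lesssim\sqrt{KL}$. The derivative of $V(t,t')$ is $-\int\psi(z)U(t,t_z)|f_z\rangle\langle f_z|U(t_z,t')\,dz$. Its kernel, with derivatives, is

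$$\lesssim\varpi_2\,\sup_a\int_a|\psi|\,dz\lesssim\varpi_2\|\psi\|. \tag{2.6}$$

So the segment cannot leave $\mathcal G_2$. ∎

Step 3 in the proof of Lemma 4 below applies to the explicit free symbol $1/d$. It shows that $\varphi=0$ satisfies (R3) and (R4) with a constant $C_1$ depending only on $\mu$. We will take $K=C_1+3$. Then $0$ is an interior point of $\mathcal G_1$.

### 2.5 A Log-Concave Measure

**Lemma 3.** *There is a function $\Phi$ such that $\Phi(\varphi)-CKL\|\varphi\|^2$ is concave, $e^\Phi=F^2$ on $\mathcal G_2$, and, for all $\varphi,u,v$,*

$$F^2\le e^\Phi,\qquad F^2G(u,v)^2\lesssim KL\,e^{-2\theta|x_u-x_v|}\,e^\Phi. \tag{2.7}$$

*Proof.* For a real matrix $A$, apply $x\le e^{x-1}$ to the eigenvalues of $(1+A)^*(1+A)$. This shows that $|\det(1+A)|$ is at most $\exp(\operatorname{Tr}A+\frac12\|A\|^2_{\rm HS})$. The norm of the adjugate of $1+A$ is at most $\sqrt e$ times the same expression.

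Let $\varphi_0\in\mathcal G_2$ and $|\vartheta|\le\theta$. Let $G^\vartheta(u,v)=e^{\vartheta\cdot(x_u-x_v)}G(u,v)$, evaluated at $\varphi_0$. By (2.5) and Lemma 2(a),

$$|G^\vartheta(u,v)|^2\lesssim KL,\qquad\int|G^\vartheta(z,v)|^2\,dz\lesssim KL .$$

In particular, $\|G^\vartheta\psi\|^2_{\rm HS}\lesssim KL\|\psi\|^2$.

At $\varphi=\varphi_0+\psi$ we have $F(\varphi)=F(\varphi_0)\det(1+G^\vartheta\psi)$, and the conjugated kernel is $G^\vartheta-G^\vartheta\psi(1+G^\vartheta\psi)^{-1}G^\vartheta$. Choose $\vartheta$ parallel to $x_u-x_v$. We obtain (2.7) with $\Phi$ replaced by

$$\ln F(\varphi_0)^2+2\int G(z,z)\psi(z)\,dz+CKL\|\psi\|^2 ,$$

where $G(z,z)$ is evaluated at $\varphi_0$. Define $\Phi$ as the infimum of these paraboloids over $\varphi_0\in\mathcal G_2$. ∎

Let $\tilde{\mathbb P}$ be the probability measure proportional to $e^\Phi\,d\mathbb P_0$. Since $gKL$ is small, its density is log-concave relative to $e^{-\|\varphi\|^2/4g}$. The Poincaré and concentration inequalities for such measures [19] state that

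$$\widetilde{\operatorname{Var}}\,Y\le2g\,\tilde{\mathbb E}\|\partial Y\|^2,\qquad\tilde{\mathbb P}\big(Y\ge\tilde{\mathbb E}Y+t\big)\le e^{-t^2/4g}\quad\text{for 1-Lipschitz }Y. \tag{2.8}$$

The first inequality extends to Hilbert space valued $Y$. Applying it to $|Y-\tilde{\mathbb E}Y|^{n/2}$ and using Hölder's inequality gives

$$\tilde{\mathbb E}|Y-\tilde{\mathbb E}Y|^n\lesssim g^{n/2}\,\tilde{\mathbb E}\|\partial Y\|^n. \tag{2.9}$$

We argue by continuity in $\tau\in(0,1]$, under the hypothesis

$$\tilde{\mathbb P}(\mathcal G_1)\ge\tfrac12\quad\text{for all profiles in }\tau\mathcal P. \tag{H}$$

By (H) and (2.8), the probability that $\operatorname{dist}(\varphi,\mathcal G_1)>\eta/2$ is tiny. Let

$$\Theta=\min\big\{1,\,(2-2\operatorname{dist}(\varphi,\mathcal G_1)/\eta)_+\big\}.$$

This cutoff is supported in $\mathcal G_2$ and equals one outside an event of tiny probability. By (2.7), $\mathbb P$ and $\tilde{\mathbb P}$ differ by a tiny amount in total variation, and

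$$\mathbb E\sup_{u,v}e^{2\theta|x_u-x_v|}G(u,v)^2\lesssim KL. \tag{2.10}$$

Also by (2.7), for linear or quadratic expressions in $G$ we may replace $\mathbb E[\,\cdot\,]$ by $\tilde{\mathbb E}[\Theta\,\cdot\,]$ with a tiny, exponentially decaying error. Terms containing $\partial\Theta$ or $\Theta-\Theta^2$ are tiny as well.

### 2.6 The Self-Energy

**Lemma 4.** *Assume (H), and let $\bar{\mathbf G}=\tilde{\mathbb E}\Theta\mathbf G$. Then $\|\bar{\mathbf G}\|\lesssim\lambda$. For all test operators $X$ and all Whitney pairs of side $R\le\lambda^6$,*
$$[\tilde{\mathbb E}\Theta X]_{w,B,B'}\le C_1,$$
*where $C_1$ depends only on $\mu$.*

*Proof.* **Step 1: Approximate symmetry.** Let $k(u,v)$ be the kernel of $\tilde{\mathbb E}\Theta(\mathbf G-1)$ or of $\tilde{\mathbb E}\Theta(\mathbf G-1)^*1_I(\mathbf G-1)$. The other $Q_I$ is treated in the same way. Up to tiny errors, $k$ is either $\bar G(u,v)$, or the integral over sharp points $u'$ with time index in $I$ of

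$$\tfrac14\big(\mathcal C(u',u+v)-\mathcal C(u',u-v)\big).$$

Fix $x_0$. Let $x_v=x_0$, and let $\mathcal R$ be a Euclidean motion with $|\mathcal Rx_0-x_0|\le\sqrt\ell$. Consider the cone

$$\big(\mathsf g(x_0)-\tau g(\sqrt\ell+|x-x_0|)/\ell\big)_+$$

and its image under $\mathcal R$. Both lie below $\mathsf g$, belong to $\tau\mathcal P$, and differ from $\mathsf g$ by $\lesssim(\sqrt\ell+|x-x_0|)/\ell$. Their correlation functions are related by $\mathcal R$, up to errors that vanish as $\delta\to0$.

Interpolate linearly between $\mathsf g$ and each cone, using (2.2) and (2.10). This gives

$$|k(\mathcal Ru,\mathcal Rv)-k(u,v)|\le\lambda^\kappa(\sqrt\ell+|x_u-x_v|)/\ell .$$

Since also $|k|\le\lambda^\kappa e^{-\theta|x_u-x_v|/2}$, the difference is at most a negligible multiple of $e^{-\theta|x_u-x_v|/5}$.

Average $k$ over rotations about $x_0$, and extend the result by translation invariance. We obtain a real kernel $k^\sharp(j,j';x-y)$, radial in $x-y$. It approximates $k$ in the same sense whenever $|y-x_0|\le\sqrt\ell$.

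In the first case $k^\sharp$ depends only on $j-j'$, and we denote its Fourier transform by $\Gamma(\omega,p)-1$. In the second case we denote its spatial Fourier transform by $\hat k(j,j';p)$. Write $\langle p\rangle=(1+p^2)^{1/2}$. By (R1) and Lemma 2(a), we have the a priori bound

$$|\Gamma-1|+|\nabla_p\Gamma|+|\hat k|\le\lambda^\kappa\langle p\rangle^{-6}. \tag{2.11}$$

Let $e_p$ be $e^{ip\cdot x}$ times a smooth bump of radius $\sqrt\ell/2$ around $x_0$, normalized in $L^2$. Let $v=N^{-1/2}e^{i\omega j}e_p$. Then $\bar{\mathbf G}v=\Gamma v$ and $\bar{\mathbf G}^*v=\bar\Gamma v$ up to negligible errors, uniformly in $\omega$ and $p$. Likewise, $[x,\bar{\mathbf G}]$ acts on $v$ as $i\nabla_p\Gamma$.

**Step 2: Bounds on the symbol.** We have $\|\mathbf Gl_z\|^2\lesssim KL$ and $\int|\langle r_z,u\rangle|^2dz\lesssim\|(1-\Delta)^{-3}u\|^2$. So (2.5) and (2.8) give, for every unit vector $u$,

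$$\tilde{\mathbb E}\|\Theta\mathbf Gu-\bar{\mathbf G}u\|^2\lesssim gKL\,\tilde{\mathbb E}\|(1-\Delta)^{-3}\Theta\mathbf Gu\|^2+\text{tiny}. \tag{2.12}$$

The fluctuating part of the right side can be absorbed on the left. We may assume $gKL\le\varepsilon^2$. Then, in $L^2(\tilde{\mathbb P};\mathfrak h)$,

$$\Theta\mathbf Gv=\Gamma v+O\big(\varepsilon\langle p\rangle^{-6}|\Gamma|\big)+\text{negligible},$$

and similarly for $\mathbf G^*$. We insert this into the expectations in $v$ of the identities

$$D\mathbf G=1,\qquad\mathbf G-1=U\mathsf S\mathbf G,\qquad[x,\mathbf G]=\mathbf G\,[x,U\mathsf S]\,\mathbf G,$$
$$e^{-i\nu j}\mathbf Ge^{i\nu j}-\mathbf G=(e^{-i\nu}-1)\,e^{-i\nu j}\mathbf Ge^{i\nu j}\,U\mathsf S\mathbf G,\qquad\nu\in\tfrac{2\pi}N\mathbb Z .$$

By (R1), the operators $V$, $[x,V]$ and their adjoints have norm $\lesssim\varepsilon$, and they map $v$ to vectors of norm $\lesssim\varepsilon\langle p\rangle^{-6}$.

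The first identity gives $|1-d\,\Gamma|\lesssim\varepsilon|\Gamma|$ up to a negligible error. In particular $|\Gamma|\gtrsim1$. The last two identities then show that the self-energy $\Sigma=1/\Gamma-d$ satisfies

$$|\Sigma|+|\nabla_p\Sigma|\lesssim\varepsilon,\qquad|\Sigma(\omega,p)-\Sigma(\omega',p)|\lesssim\varepsilon|\omega-\omega'|. \tag{2.13}$$

Let $\nabla$ comprise $\nabla_p$ and the difference quotient in $\omega$. The same identities bound $|\Gamma-1|$ by $C\langle p\rangle^{-6}|\Gamma|$, and $|\nabla\Gamma|$ by $C\langle p\rangle^{-6}|\Gamma|^2$ (with neighboring frequencies in the difference quotient), up to negligible errors. These errors are removed by (2.11), at the cost of one power of $\langle p\rangle$.

Let $J=[\sqrt\mu/2,2\sqrt\mu]$ and $|\omega|\le\pi$. Outside the region $|\omega|\le1$, $|p|\in J$, we have $|d|\gtrsim1$ and hence $|\Gamma|\lesssim1$.

Inside this region we use that $\Gamma(-\omega,p)=\overline{\Gamma(\omega,p)}$. With (2.13) this gives $|\mathrm{Im}\,\Sigma|\lesssim\varepsilon|\omega|$, and so $|1/\Gamma|\gtrsim|\omega|$. Moreover, $\mathrm{Re}(1/\Gamma)$ increases in $|p|$ with slope $\gtrsim1$. Let $p_F\in J$ minimize $|\mathrm{Re}(1/\Gamma(\pi/N,\cdot))|$. Then

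$$\big||p|-p_F\big|\lesssim|\mathrm{Re}(1/\Gamma(\pi/N,p))|\lesssim|1/\Gamma(\omega,p)|+|\omega| .$$

With $\zeta=\min\{1,\,|\omega|+||p|-p_F|\}$, we conclude that

$$|\Gamma-1|\lesssim\langle p\rangle^{-5}\zeta^{-1},\qquad|\nabla\Gamma|\lesssim\langle p\rangle^{-5}\zeta^{-2}. \tag{2.14}$$

Thus, near every $x_0$, $\bar{\mathbf G}$ agrees up to a negligible error with a multiplier bounded by $CN$. Its kernel decays on the scale $\lambda^5\ll\sqrt\ell$. Hence $\|\bar{\mathbf G}\|\lesssim\lambda$.

**Step 3: Bounds on the kernels.** Since $\Gamma$ is radial, the first kernel is $k^\sharp(j;x)=\text{const}\cdot|x|^{-1}\mathsf h(j,|x|)$. Here $\mathsf h$ is the inverse Fourier transform, in two variables, of

$$(\omega,y)\mapsto y\,\big(\Gamma(\omega,|y|)-1\big),\qquad y\in\mathbb R .$$

For $R\ge1$, split this symbol smoothly at $\zeta\sim1/R$. By (2.14), the inner part has $L^1$ norm $\lesssim1/R$, and the gradient of the outer part has $L^{n'}$ norm $\lesssim R^{2/n}$. Sums over $\omega$ are bounded by the corresponding integrals because $|\omega|\ge\pi/N$. The Hausdorff–Young inequality gives

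$$\|\mathsf h\|_{L^n(R\le1+|j|+|x|\le2R)}\lesssim R^{2/n-1}.$$

On a Whitney pair of side $r$ and time distance $t$, the $\ell^n$ norm of the blocks of $k^\sharp$ is therefore

$$\lesssim r^{6/n-1}(r+t)^{2/n-1}=r^{8/n}w_1 .$$

For $r\sim1$ we use here that $\int_{|x|\lesssim1}|k^\sharp|^2d^3x\lesssim\|\mathsf h(j,\cdot)\|^2_{L^n(0,C)}$. This proves the claim for $X=\mathbf G-1$. Since $w_1\le w_2$, it also bounds the terms of $Q_I-1_I$ that are linear in $\mathbf G-1$.

For the second kernel, let $t=|I|$. By Cauchy–Schwarz, and up to negligible errors,

$$|\hat k(j,j';p)|\le\max_j\ \tilde{\mathbb E}\,\|\Theta1_I(\mathbf G-1)(\delta_j\otimes e_p)\|^2 .$$

Split the right side into mean and variance. The variance is estimated as in (2.12), now using $\|1_I\mathbf Gl_z\|^2\lesssim K\ln(2+t)$. In the mean we use Plancherel's identity for $|\omega|>1/t$ and the triangle inequality for $|\omega|\le1/t$. The right side is then at most a constant times

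$$\langle p\rangle^{-10}\bigg[\frac1N\sum_{|\omega|>1/t}\zeta^{-2}+t\Big(\frac1N\sum_{|\omega|\le1/t}\zeta^{-1}\Big)^2+gK\ln(2+t)\,\frac1N\sum_\omega\zeta^{-2}\bigg].$$

Integrated against $(1+1/|p|)\,d^3p$, the three terms are $\lesssim\ln(2+t)$, $\lesssim1$ and $\lesssim gKL\ln(2+t)$, respectively. Negligible errors are again controlled at large $p$ by (2.11).

Since $\hat k$ is radial, its Fourier transform involves the factor $\sin(|p||x|)/(|p||x|)$. Hence $|k^\sharp(j,j';x)|\lesssim\ln(2+t)/(1+|x|)$, which is the claim for $Q_I$. As $gKL\le1$, none of the constants depends on $K$. ∎

### 2.7 Proof of Proposition 1

**Lemma 5.** *Under (H), $\tilde{\mathbb P}(\mathcal G_1)\ge\frac34$ for all profiles in $\tau\mathcal P$.*

*Proof.* We check the four conditions with $i=1$. In Appendix B we show that (R1) fails with probability at most $0.05$.

*Conditions (R3) and (R4).* On $\mathcal G_2$ these hold automatically for two kinds of Whitney pairs. For pairs of side $R>\lambda^6$ they hold by exponential decay. For pairs farther than $\ell$ from $\mathcal B$ they hold because $V$ is exponentially small there, so that the test operators agree with the free ones up to negligible errors. At most $\ell^\kappa$ conditions remain.

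For each of these let $Y=\Theta\,[X]_{w,B,B'}$. Apply (2.9) to every block of $\Theta X$. By Lemma 2(c) and Lemma 4,

$$\tilde{\mathbb E}Y\le C_1+CK^2\sqrt{gL}+\text{tiny}\le C_1+1 .$$

By Lemma 2(c), $Y$ has Lipschitz constant $\lesssim K^2+K/\eta$, which does not depend on $\lambda$. By (2.8), $\tilde{\mathbb P}(Y>C_1+2)\le e^{-c(K)/g}$. Since $K=C_1+3$, the probability that (R3) or (R4) fails is tiny.

*Condition (R2).* We use a matrix moment inequality in the manner of [20]. Let $Y=\Theta(\mathbf G-\mathbf G_0)$, where $\mathbf G_0$ is the value of $\mathbf G$ at $\varphi=0$. Let $k=2m+1$, and write $|||A|||=(\tilde{\mathbb E}\operatorname{Tr}|A|^{2k})^{1/2k}$.

Let $\mathsf Y$ be the Hermitian dilation of the difference of two independent copies of $Y$. Since $k$ is odd, $\mathsf Y^k$ has mean zero. Applying (2.8) to its entries gives

$$\tilde{\mathbb E}\operatorname{Tr}\mathsf Y^{2k}\lesssim gk^2\,\tilde{\mathbb E}\operatorname{Tr}\Big(\mathsf Y^{2k-2}\int(\partial_z\mathsf Y)^2dz\Big),$$

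where the gradient is taken in both copies. By Lemma 2(a),

$$\int\partial_z\mathbf G\,\partial_z\mathbf G^*\,dz\lesssim KL\,\mathbf G\Pi\mathbf G^*,\qquad\Pi=\int|l_z\rangle\langle l_z|\,dz .$$

Here $\|\Pi\|\lesssim1$ and $\operatorname{Tr}\Pi\lesssim\beta\ell^3$, so that $(\operatorname{Tr}\Pi^k)^{1/2k}\lesssim\lambda$. The same holds for the adjoint, with $r_z$ in place of $l_z$.

By Lemma 4, $\Theta\mathbf G$ differs from $Y-\tilde{\mathbb E}Y$ by an operator of norm $\lesssim\lambda$. Hölder's inequality therefore gives

$$|||Y-\tilde{\mathbb E}Y|||\lesssim k\sqrt{gKL}\,\big(|||Y-\tilde{\mathbb E}Y|||+\lambda^2\big)+\text{tiny}.$$

For small $c_0$ the left side is thus at most $\lambda^2$. By Markov's inequality, $\|\mathbf G\|>\lambda^3$ has probability at most $0.05$. ∎

For fixed $\delta$ the field $\varphi$ is finite-dimensional, and $\Phi$ does not depend on the profile. Hence $\tilde{\mathbb P}(\mathcal G_1)$, for the profile $\tau\mathsf g$, is continuous in $\tau$ uniformly in $\mathsf g\in\mathcal P$. It tends to one as $\tau\to0$, because $0$ is an interior point of $\mathcal G_1$. By Lemma 5, (H) holds for $\tau=1$.

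Part (a) of Proposition 1 now follows from (2.10). Part (b) follows from (2.5) and Lemma 2(a), since the contribution from outside $\mathcal G_2$ is tiny by (2.7).

For part (c), take $x_0=0$ and $N$ large. Up to a negligible error, the function in question is $-N^{-1}\sum_\omega(\Gamma(\omega,p)-1)$. By (2.13), $\mathrm{Re}(1/\Gamma(\pi/N,p_F))=0$ and $|p_F-\sqrt\mu|\lesssim\varepsilon$.

Put $v_F=2s\sqrt\mu$ and $y=|p|-p_F$. For $|\omega|,|y|\le\varepsilon$, (2.13) gives

$$1/\Gamma=(i\omega+v_Fy)(1+O(\varepsilon)),\qquad\partial_y(1/\Gamma)=v_F(1+O(\varepsilon)).$$

Let $\Gamma_\pm$ be the values of $\Gamma$ at $|p|=p_F\pm y_\pm$, where $y_\pm\in[CT,2CT]$. We write $\Gamma_+-\Gamma_-=\Gamma_+\Gamma_-(1/\Gamma_--1/\Gamma_+)$, and use (2.14) for $|\omega|>\varepsilon$. This gives

$$\frac1N\sum_\omega(\Gamma_+-\Gamma_-)=\frac12\tanh\frac{Nv_Fy_+}2+\frac12\tanh\frac{Nv_Fy_-}2+O(\varepsilon)+O(CT/\varepsilon).$$

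The right side exceeds $0.8$ if $C$ is large and $T$ is small. This completes the proof of Proposition 1. ∎

## Appendix A. A Product Estimate

In this appendix $|A|(a,b)$ denotes the operator norm of a block. In particular, the identity operator satisfies $[\,|1|\,]_w\lesssim1$.

**Lemma 6.** *Suppose that $[\,|A|\,]_{w_1}\le1$, $\|A\|_{q'\to n}\le1$ and $[\,|A'|\,]_w\le1$. Suppose also that either $w=w_2$, or $w=w_1$ and $\|A'^*\|_{q'\to n}\le1$. Then, for block diagonal $\Psi$ and every Whitney pair of side $R$,*

$$[A\Psi A']_{w,B,B'}\lesssim\|\Psi\|_{\rm HS},\qquad\Big[\Big(\sum_c|A|(\cdot,c)^2\,|A'|(c,\cdot)^2\Big)^{1/2}\Big]_{w,B,B'}\lesssim\sqrt{\ln2R}.$$

*Proof.* Let $B_1,B_2$ be any cubes of side $R'$ at spatial distance $\lesssim R'$. The product $B_1\times B_2$ is covered by $\lesssim(R'/r)^5$ Whitney pairs of each side $r\lesssim R'$. Hence

$$\|k/w\|_{\ell^n(B_1\times B_2)}\lesssim[k]_w\,R'^{\,8/n}. \tag{A.1}$$

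Tile the sites by cubes $\mathsf C$ of side $R$. Let $(d-1)R$ and $\sigma R$ be the spatial and temporal distances from $\mathsf C$ to $B$, and regard $w$ as a function of $(r,t)$. Call $\mathsf C$ *separated* from $B$ if $d\ge2$ or $R=1$. Call it *adjacent* to $B$ if it is not separated and $\sigma\le1$.

By (A.1) with $R'\sim dR$, a kernel with $[k]_w\le1$ satisfies

$$\|k\|_{\ell^n(B\times\mathsf C)}\lesssim(dR)^{8/n}\,w(dR,\sigma R)\qquad\text{if }\mathsf C\text{ is separated from }B, \tag{A.2}$$

$$\|k\|_{\ell^n(B;\,\ell^q(\mathsf C))}\lesssim(dR)^{8/n}R^{8/5}\,w(dR,\sigma R)\qquad\text{if }w=w_2\text{ or }\mathsf C\text{ is not adjacent to }B. \tag{A.3}$$

For (A.3) we use Hölder's inequality with $\frac1q-\frac1n=\frac25$. The singularity $r^{-1.1}$ of $w_1$, and the singularity $r^{-1}$ of $w_2$, are in $\ell^{5/2}$ locally in three dimensions.

We split the sum over the middle site $c$ according to the cubes $\mathsf C$. Call $\mathsf C$ *exceptional* if it is adjacent to $B$, or if $w=w_1$ and it is adjacent to $B'$. Every cube is separated from $B$ or from $B'$. So for a non-exceptional cube we can apply (A.2) to one factor and (A.3) to the other.

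Let $\sigma'R$ be the temporal distance from $\mathsf C$ to $B'$. Since $\frac1q+\frac1n=\frac12$, Hölder's inequality bounds the $\ell^n(B\times B')$ norm of the contribution of $\mathsf C$. The bound is $\|\Psi1_{\mathsf C}\|_{\rm HS}\,y_{\mathsf C}$ in the first expression and $y_{\mathsf C}$ in the second, where

$$y_{\mathsf C}\lesssim R^{8/n}\,d^{16/n}\,w_1(d,\sigma)\,w(dR,\sigma'R).$$

By the Cauchy–Schwarz and Minkowski inequalities, it suffices to estimate $\sum y_{\mathsf C}^2$. There are $\lesssim d^2$ cubes for each integer value of $d$ and $\sigma$.

For $w=w_2$, the sum is $\lesssim R^{16/n-2}\sum_dd^{-1.4}$. For $w=w_1$, let $\sigma_0R$ be the time distance of $B$ and $B'$. Then

$$\sum_\sigma(d+\sigma)^{-1.8}(d+\sigma')^{-1.8}\lesssim d^{-0.8}(1+\sigma_0)^{-1.8},$$

and the sum is $\lesssim R^{16/n-4}(1+\sigma_0)^{-1.8}\sum_dd^{-1.6}$. In both cases this is a constant times $R^{16/n}w^2$, with $w$ evaluated on $B\times B'$, as required.

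There are boundedly many exceptional cubes. By symmetry, let $\mathsf C$ be adjacent to $B$. It is then separated from $B'$, and $A'$ obeys (A.2) on $\mathsf C\times B'$.

For the first expression we use the bound $\|A\|_{q'\to n}\le1$. It extends to Hilbert–Schmidt valued functions by Minkowski's inequality, because $q'\le2\le n$. Since $\frac1{q'}=\frac12+\frac1n$, the contribution is at most $\|\Psi\|_{\rm HS}\,\big\||A'|\big\|_{\ell^n(\mathsf C\times B')}$.

For the second expression, decompose $A$ into $O(\ln2R)$ pieces $A_r$, according to the dyadic space-time distance $r$ of the two sites. On cubes of side a small multiple of $r$, (A.3) gives $\big\||A_r|\big\|_{\ell^n(\ell^q)}\lesssim1$. By Hölder's inequality on each such cube, the kernel $|A_r|^2$ is a bounded operator on $\ell^{n/2}$. Applying it to $|A'|(\cdot,b)^2$ and summing over $r$ proves the claim. ∎

## Appendix B. The Propagator over One Slab

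We show that, under (H), condition (R1) with $i=1$ fails with $\tilde{\mathbb P}$-probability at most $0.05$.

First consider $\mathbb P_0$. Expand $V=\sum_{k\ge1}V_k$ in powers of $\varphi$. Each atom time occurs at most once in a term, so $V_k$ is a multilinear polynomial of degree $k$ in independent Gaussians.

Its coefficients are chains of the Gaussian kernels $e^{-t\xi}f_z$ and $\langle f_z,e^{-t\xi}f_{z'}\rangle$, with $0\le t\le1$. These kernels and their derivatives are $\lesssim\varpi^2$. Let $\varpi_2'$ be defined like $\varpi_2$, with $\varpi^2$ in place of $\varpi$. Then each fixed derivative of the kernel of $V_k$ has $L^2(\mathbb P_0)$ norm at most $(Cg)^{k/2}\varpi_2'$.

Moving $t$ or $t'$ by a multiple $\Delta t$ of $\delta$ changes it by at most $\sqrt{\Delta t}$ times the same bound. Intermediate times are reached by the free evolution.

Gaussian hypercontractivity [21] states that the $L^P$ norm of a polynomial of degree $k$ is at most $P^{k/2}$ times its $L^2$ norm. For small $gP$ we can therefore sum over $k$. Take the supremum of the derivatives in (R1) over $t,t'$ in one slab and $x,y$ in a pair of unit cubes. By Kolmogorov's continuity theorem, it has $L^P$ norm $\lesssim\sqrt{gP}\,\varpi_2'$.

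The ratio $\varpi_2'/\varpi_2$ decays exponentially in $|x-y|$ and in the distance from $\mathcal B$. Its $P$th power, summed over slabs and pairs of cubes, is at most $C^P\beta\ell^3$. Choose $P=4mL$. By Markov's inequality, with probability at least $0.99$ all these derivatives are $\lesssim\sqrt{gmL}\,\varpi_2$. For small $c_0$ this is at most $\frac12\varepsilon\varpi_2$.

To pass to $\mathbb P$ we use Föllmer's coupling [22]. A field with law $\mathbb P$ can be written as $\varphi_0+\psi$, where $\varphi_0$ has law $\mathbb P_0$. The field $\psi(z)$ is an average of conditional expectations of $\mathsf g\,\partial_z\ln F^2=2\mathsf g\,G(z,z)$. By (2.10),

$$\mathbb E\sup_z|\psi(z)|\lesssim g\sqrt{KL}.$$

The first bound in (2.6) uses only (R1). So adding $\psi$ preserves (R1), with $\varepsilon$ in place of $\varepsilon/2$, outside an event of probability $0.01$. Since $\mathbb P$ and $\tilde{\mathbb P}$ differ by a tiny amount, the claim follows.
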